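\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Symb}{Symb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Li}{\mathscr{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
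\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}

\title{On the non-vanishing of $\Li$-invariants for a positive proportion of newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1996, Barré-Sirieix, Diaz, Gramain and Philibert proved that the $\Li$-invariant of an elliptic curve over $\Q$ with multiplicative reduction at $p$ is non-zero. The same is conjectured for every newform which is Steinberg at $p$. For every prime $p$ and every even weight, including weight $2$, we prove this conjecture for a positive proportion of the newforms of level $Np$, where $N$ is a large prime. As an application, we determine the order of the exceptional zero for a positive proportion of $p$-adic $L$-functions of prime level and weight $k\geq 10$, $k\equiv 2$ modulo $4$. The main tool in weight $2$ is a lower bound for the rank of the logarithm of the period matrix of a Mumford curve. No transcendence theory is used.
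\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime. The $p$-adic period of an elliptic curve with split multiplicative reduction at $p$ is the product of a power of $p$, a root of unity and a principal unit. The root of unity is the subject of the refined conjecture of Mazur and Tate. That conjecture was studied for the Jacobian $J_0(p)$ by de Shalit \cite{dS} and, at the Eisenstein primes, by Lecouturier \cite{Lec}; see \cite{BH,BSL} for recent work. The principal unit gives the $\Li$-invariant of Mazur, Tate and Teitelbaum \cite{MTT}, which is defined for every newform that is Steinberg at $p$. Their exceptional zero formula is now a theorem. However, it determines the order of vanishing of a $p$-adic $L$-function only when the $\Li$-invariant is non-zero, and this is an open problem. In this paper we prove that the $\Li$-invariant is non-zero for a positive proportion of newforms in each even weight.

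\subsection{Some notation}
Fix embeddings of $\overline{\Q}$ into $\C$ and $\overline{\Q}_p$. We normalize the valuation and the logarithm on $\C_p^\times$ by $\ord_p(p)=1$ and $\log_p(p)=0$. The letter $N$ always denotes a squarefree integer prime to $p$. We write $\omega(N)$ for its number of prime factors, $\varphi(N)=\prod_{q\mid N}(q-1)$ and $\psi(N)=\prod_{q\mid N}(q+1)$.

For even $k\geq 2$, let $\cF_k(Np)$ be the set of normalized newforms of weight $k$ on $\Gamma_0(Np)$. Galois conjugate forms are counted separately. By \cite{Mar}, we have
\begin{equation}\label{eq_dim}
|\cF_k(Np)|=\frac{(k-1)(p-1)\varphi(N)}{12}+O(2^{\omega(N)})
\end{equation}
with an absolute implied constant. A form $f\in\cF_k(Np)$ has $a_p(f)=\pm p^{k/2-1}$, and we call it \emph{split} if the sign is $+$. We denote by $\Li(f)\in\overline{\Q}_p$ its $\Li$-invariant at $p$. The definitions of Fontaine--Mazur, Teitelbaum, Darmon--Orton and Breuil agree up to sign conventions \cite{IoS,Col05,BDI}. These conventions will not matter.

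Let $\mathscr{D}_0$ be the group of divisors of degree zero on $\mathbf{P}^1(\Q)$. If $\Gamma\subset\GL_2(\Q)$ is a subgroup and $V$ is a $\Gamma$-module, we put $\Symb_\Gamma(V)=\Hom_\Gamma(\mathscr{D}_0,V)$.

\subsection{The non-vanishing conjecture}
If $f$ is split, its $p$-adic $L$-function vanishes at $s=k/2$, and
\begin{equation}\label{eq_MTT}
L_p'(f,k/2)=\Li(f)\cdot L^{\mathrm{alg}}(f,k/2),
\end{equation}
where $L^{\mathrm{alg}}(f,k/2)$ is the algebraic part of the central value. This is due to Greenberg and Stevens \cite{GS} for $k=2$, and to Stevens and Kato--Kurihara--Tsuji in general (\textit{cf.} \cite{Col05}). The following is part of Greenberg's conjecture on trivial zeros \cite{Gr}.

\begin{conj}\label{conj}
We have $\Li(f)\neq 0$ for every $f\in\cF_k(Np)$.
\end{conj}

The classical result is the following.

\begin{thm}[\cite{BDGP}]\label{thm_StE}
Conjecture \ref{conj} holds if $k=2$ and $f$ has rational coefficients.
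\end{thm}

\begin{rems}
\begin{enumerate}
\item The proof of Theorem \ref{thm_StE} starts from the fact that a Tate period with vanishing logarithm is algebraic. When $f$ has weight $2$ and a larger coefficient field, $\Li(f)$ is a linear combination of the logarithms of several periods. Its vanishing does not force any of them to be algebraic, and the method does not apply.
\item Individual forms can be treated numerically. For fixed level and growing weight, An \cite{An} has computed the valuations of most $\Li$-invariants from the ghost conjecture, assuming that the residual representation is reducible and generic at $p$. We know of no earlier result giving a positive proportion of forms of a fixed weight.
\end{enumerate}
\end{rems}

\subsection{The main result}
Our arguments treat all possible values of the $\Li$-invariant in the same way. Conjecture \ref{conj} concerns the case $\Li_0=0$ of the next statement.

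\begin{thm}[Main theorem]\label{main_thm}
Let $p$ be any prime and let $\Li_0\in\overline{\Q}_p$.
\begin{enumerate}
\item\label{main_2} For every squarefree $N$ prime to $p$ which is large enough in terms of $p$, we have
$$|\{f\in\cF_2(Np) : f \text{ is split and } \Li(f)\neq\Li_0\}|\ \geq\ \frac{|\cF_2(Np)|}{10^6\,p^2}.$$
\item\label{main_k} For every even $k\geq 4$ and every squarefree $N\geq 1$ prime to $p$, we have
$$|\{f\in\cF_k(Np) : \Li(f)=\Li_0\}|\ \leq\ \frac{(p-1)\psi(N)}{6}+O(2^{\omega(N)}),$$
where the implied constant is absolute.
\end{enumerate}
\end{thm}

There is no hypothesis on the residual Galois representations, and the primes $p=2,3$ are allowed. We do not prove Conjecture \ref{conj} itself, nor that it holds with density one in a fixed weight. Part (\ref{main_2}) needs $N$ to be large, so it says nothing about $J_0(p)$. We have not tried to optimize its constant.

\subsection{Strategy of the proof}
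In weight $2$, we transfer to a definite quaternion algebra. The $\Li$-invariants become the eigenvalues of an operator on the cycles of a finite graph, a quotient of the Bruhat--Tits tree. This operator is given by the logarithm of the period pairing of a Mumford curve. Rather than study a single eigenvalue, we bound the rank of the operator from below.

Following Manin and Drinfeld \cite{MD}, the logarithm of a period is a sum of logarithms of cross-ratios. Two paths at distance $d\geq 2$ in the tree contribute a term of valuation exactly $d$. We therefore look for two families of paths $(P_x)$ and $(P'_x)$ such that $P_x$ comes close to $P'_y$ only when $x=y$. Their matrix of periods has a $p$-adically dominant diagonal, so it is invertible.

The difficulty is that paths are not cycles, and the graph has very few short cycles. We get around it by arranging that the paths have far fewer endpoints than there are paths. Most linear combinations of them are then cycles. Such families are produced by a random construction.

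In weight $k\geq 4$ we use the $p$-adic Langlands correspondence. By a theorem of Breuil, all the forms with a given $\Li$-invariant define modular symbols with values in the dual of one Banach representation. Its reduction modulo $p$ has bounded length, so we can bound the number of these symbols by spaces of forms of small weight. This is in the spirit of the finiteness of global over local deformation rings \cite{AC}, but it gives an explicit constant, which is small enough to be useful for $k=4$.

\subsection{Applications}
The first application is the statement in the title.

\begin{cor}\label{cor_prop}
Fix an even integer $k\geq 2$.
\begin{enumerate}
\item For each prime $p$, Conjecture \ref{conj} holds for a positive proportion of $\cF_k(Np)$ as $N\to\infty$ through the primes.
\item If $k\geq 4$, it holds for a proportion at least $1-\frac{2}{k-1}-o(1)$ of $\cF_k(Np)$ as $N\to\infty$ through the primes, uniformly in $p$. The same bound holds for $\cF_k(p)$ as $p\to\infty$.
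\end{enumerate}
\end{cor}

In prime level, this proportion is large enough to be combined with the known non-vanishing of central values.

\begin{thm}\label{thm_simple}
Fix $k\geq 10$ with $k\equiv 2$ modulo $4$. As $p\to\infty$, a proportion at least $\frac12-\frac{4}{k-1}-o(1)$ of the split forms $f\in\cF_k(p)$ satisfy
$$\ord_{s=k/2}L_p(f,s)=1+\ord_{s=k/2}L(f,s)=1.$$
\end{thm}

\section{Proof of the main theorem in weight two}

\subsection{Notation and conventions}
Let $\cT$ be the Bruhat--Tits tree of $\PGL_2(\Q_p)$ and let $d$ be its distance function. It is $(p+1)$-regular, and its set of ends is $\mathbf{P}^1(\Q_p)$. An oriented edge $e$ has a source $s(e)$ and a target $t(e)$. We write $U_e\subset\mathbf{P}^1(\Q_p)$ for the set of ends to which it points.

Let $\Gamma\subset\PGL_2(\Q_p)$ be a discrete cocompact subgroup, possibly with torsion. Let $C(\Gamma)$ be the space of $\Gamma$-invariant harmonic cocycles. These are the $\Gamma$-invariant $\C_p$-valued functions $c$ on oriented edges which change sign with the orientation and satisfy $\sum_{s(e)=v}c(e)=0$ for each vertex $v$. Such a function is bounded. It defines a measure $\mu_c$ of total mass zero on $\mathbf{P}^1(\Q_p)$ by $\mu_c(U_e)=c(e)$.

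Let $\Q_{p^2}$ be the unramified quadratic extension of $\Q_p$. If $\lambda$ is a linear combination of $\log_p$ and $\ord_p$, define $\kappa_\lambda:C(\Gamma)\to\Hom(\Gamma,\C_p)$ by
\begin{equation}\label{eq_kappa}
\kappa_\lambda(c)(\gamma)=\int_{\mathbf{P}^1(\Q_p)}\lambda\Big(\frac{z-\gamma\tau}{z-\tau}\Big)\,d\mu_c(z).
\end{equation}
This does not depend on the choice of $\tau\in\Q_{p^2}\setminus\Q_p$. The map $\kappa_{\ord_p}$ is an isomorphism, and Teitelbaum's $\Li$-operator \cite{Tei} is
$$\Li_\Gamma=\kappa_{\ord_p}^{-1}\circ\kappa_{\log_p}.$$

Call a vertex $v$ of $\cT$ \emph{regular} if $d(v,\gamma v)>110$ for all $\gamma\neq 1$ in $\Gamma$. This depends only on the orbit of $v$. Our key result is the following, in which $\Gamma$ need not be arithmetic.

\begin{thm}\label{thm_rank}
Let $n$ be the number of $\Gamma$-orbits of vertices of $\cT$, and assume that at least half of these orbits are regular. Then for every $\Li_0\in\C_p$ we have
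$$\rank(\Li_\Gamma-\Li_0)\ \geq\ \frac{n}{400000\,p}.$$
\end{thm}

We keep these hypotheses until the end of \S\ref{sec_periods}. Put
$$m=\begin{cases}1&\text{if } p>2,\\ 2&\text{if } p=2,\end{cases}\qquad R=24,\qquad \delta=\frac{1}{50000\,p},\qquad \varepsilon=\frac{\delta}{32}.$$
A ball of radius $m$ in $\cT$ has at most $5p$ vertices. Since $2^{22}>32\cdot 50000$, we have
\begin{equation}\label{eq_eps}
\varepsilon\, p^{R-1}\geq 1.
\end{equation}

\subsection{Construction of two families of paths}
Consider the finite tree made of two paths of length $2R$, together with a path of length $m$ joining their midpoints. A \emph{configuration} $x$ is an embedding of this tree, with its vertices labelled, into $\cT$. We denote the two long paths by
$$P_x=[a_x,b_x]\quad\text{and}\quad P'_x=[a'_x,b'_x],$$
and their midpoints by $o_x$ and $o'_x$. Thus $d(P_x,P'_x)=m$. The vertices $a_x,b_x,a'_x,b'_x$, numbered from $1$ to $4$, are the \emph{tips} of $x$. The $i$th \emph{leg} is the path of length $R$ from the $i$th tip to the corresponding midpoint. We say that $x$ is regular if $o_x$ is.

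The number of embeddings of a finite tree into $\cT$ sending a given vertex to a given vertex is
$$(p+1)\prod_w \frac{p!}{(p+1-\deg w)!},$$
where $w$ runs through the vertices of the finite tree. In particular, it does not depend on the given vertices. Let $K$ be this number for configurations. A configuration with a given midpoint is obtained by first choosing the joining path and the edge of each leg which touches it. Each leg is then continued independently in one of $p^{R-1}$ ways. This has two consequences:
\begin{equation}\label{eq_count}
K\geq p^{4(R-1)},\qquad |\{\text{configurations with } j \text{ prescribed legs}\}|\leq Kp^{-j(R-1)}\quad(1\leq j\leq 4).
\end{equation}

Two configurations $x$ and $y$ are \emph{close} if $d(P_x,P'_y)\leq m$ or $d(P_y,P'_x)\leq m$.

\begin{lem}\label{lem_legs}
Let $x$ and $y$ be close regular configurations. If their $i$th tips are in the same $\Gamma$-orbit, then their $i$th legs are equal.
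\end{lem}

\begin{proof}
By symmetry we may assume that $d(P_x,P'_y)\leq m$. Every vertex of $x$ is within $R+m$ of $o_x$, and every vertex of $y$ is within $3R+3m$ of $o_x$. An element $\gamma\in\Gamma$ sending a tip of $x$ to a tip of $y$ therefore satisfies $d(o_x,\gamma o_x)\leq 4R+4m\leq 104$. Hence $\gamma=1$, and the $i$th tips are equal.

Suppose that the common tip $a$ lies on $P_x$ and $P_y$. Choose $v\in P_x$ with $d(v,P'_y)\leq m$. The vertices in the component of $\cT\setminus\{o_y\}$ containing $a$ are at distance more than $m$ from $P'_y$. So $v$ is not among them, and $o_y\in[a,v]\subset P_x$. Since $d(a,o_y)=R$, we get $o_y=o_x$, and the legs are equal.

If the common tip $a'$ lies on $P'_x$ and $P'_y$, choose $v\in P'_y$ with $d(v,P_x)\leq m$. The same argument gives $o'_x\in[a',v]\subset P'_y$, and so $o'_x=o'_y$.
\end{proof}

\begin{prop}\label{prop_paths}
There exist a finite set $X$ of regular configurations and four sets $S_1,\dots,S_4$ of $\Gamma$-orbits of vertices with the following properties.
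\begin{enumerate}
\item\label{P1} For each $x\in X$ and each $i$, the orbit of the $i$th tip of $x$ belongs to $S_i$.
\item\label{P2} If $x,y\in X$ and $\gamma\in\Gamma$, then $d(\gamma P_x,P'_y)>m$ unless $x=y$ and $\gamma=1$.
\item\label{P3} We have $|X|-(|S_1|+|S_2|+|S_3|+|S_4|)\geq\delta n/8$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the deletion method of probabilistic combinatorics. Let $\mathcal{X}$ be the set of $\Gamma$-orbits of regular configurations. Regular vertices have trivial stabilizers, so $|\mathcal{X}|\geq Kn/2$. Say that two distinct elements of $\mathcal{X}$ are \emph{in conflict} if they have close representatives. Define $\theta$ by
$$\theta\varepsilon^4K=\delta.$$
By (\ref{eq_eps}) and (\ref{eq_count}) we have $\theta\leq 1$.

Make the following random choices, all independently. For each $i$, put each orbit of vertices in $S_i$ with probability $\varepsilon$. Mark each element of $\mathcal{X}$ with probability $\theta$. Call an element of $\mathcal{X}$ \emph{selected} if it is marked and its $i$th tip is in $S_i$ for all $i$. This happens with probability $\delta/K$.

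Fix a regular configuration $x$ and condition on its orbit being selected. We bound the expected number of selected orbits in conflict with it. Each orbit in conflict with that of $x$ has a representative $y$ close to $x$. Let $I\subset\{1,2,3,4\}$ be the set of $i$ such that the $i$th tips of $x$ and $y$ are in the same orbit. The conditional probability that the orbit of $y$ is selected is $\theta\varepsilon^{4-|I|}$.

The number of configurations close to $x$ is at most $2\cdot(2R+1)^2\cdot 5p\cdot K$. Indeed, one chooses a vertex of $P_x$ or $P'_x$, a vertex within distance $m$ of it, the position of the latter on $P'_y$ or $P_y$, and then $y$. So the orbits with $I=\emptyset$ contribute at most $24010\,p\,\delta$.

For a given non-empty $I$, Lemma \ref{lem_legs} and (\ref{eq_count}) show that the contribution is at most
$$\theta\varepsilon^{4-|I|}\cdot Kp^{-|I|(R-1)}=\delta\,(\varepsilon p^{R-1})^{-|I|}\leq\delta.$$
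The conditional expectation is thus at most $(24010\,p+15)\delta\leq 1/2$. Hence, with conditional probability at least $1/2$, no selected orbit is in conflict with that of $x$.

Let $X$ be a set of representatives of the selected orbits which are in conflict with no selected orbit. The expected value of $|X|$ is at least $\frac{Kn}{2}\cdot\frac{\delta}{K}\cdot\frac12=\frac{\delta n}{4}$. The expected value of $\sum_i|S_i|$ is $4\varepsilon n=\delta n/8$. So some outcome satisfies (\ref{P3}).

Property (\ref{P1}) holds by construction, and so does (\ref{P2}) when $x\neq y$. Finally, if $d(\gamma P_x,P'_x)\leq m$, then $d(o_x,\gamma o_x)\leq 2R+2m$, so $\gamma=1$.
\end{proof}

\subsection{The matrix of periods}\label{sec_periods}
Fix $X$ and $S_1,\dots,S_4$ as in Proposition \ref{prop_paths}, and put $\lambda=\log_p-\Li_0\cdot\ord_p$. We have $\kappa_\lambda=\kappa_{\ord_p}\circ(\Li_\Gamma-\Li_0)$, so we must bound the rank of $\kappa_\lambda$ from below.

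The reduction map $\red$ sends $\Q_{p^2}\setminus\Q_p$ equivariantly onto the set of vertices of $\cT$. For $z\in\mathbf{P}^1(\Q_p)$, let $\red(z)$ be the corresponding end. Write
$$[z_1,z_2;z_3,z_4]=\frac{(z_1-z_3)(z_2-z_4)}{(z_1-z_4)(z_2-z_3)}=1+\frac{(z_1-z_2)(z_3-z_4)}{(z_1-z_4)(z_2-z_3)}.$$

\begin{lem}\label{lem_cross}
Let $z_1,\dots,z_4\in\mathbf{P}^1(\Q_{p^2})$ have distinct reductions. Suppose that the geodesics $[\red z_1,\red z_2]$ and $[\red z_3,\red z_4]$ are at distance $r\geq m$. Then $\lambda([z_1,z_2;z_3,z_4])$ has valuation exactly $r$.
\end{lem}

\begin{proof}
Using $\PGL_2(\Q_p)$, we may assume that the shortest path from the first geodesic to the second goes from the vertex of the disc $p^r\Z_p$ to that of $\Z_p$. Then $|z_1|,|z_2|\leq p^{-r}$ and $|z_1-z_2|=p^{-r}$, while $|z_3|,|z_4|\geq 1$ and $|z_3^{-1}-z_4^{-1}|=1$. The cross-ratio is therefore $1+p^ru$ with $u$ a unit. Its valuation is $0$, and its logarithm has valuation $r$ because $r>1/(p-1)$.
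\end{proof}

For each vertex $v$ choose $\tau_v\in\Q_{p^2}\setminus\Q_p$ with reduction $v$. We do this so that $\tau_{\gamma v}=\gamma\tau_v$ whenever $v$ has trivial stabilizer. This applies to the tips of regular configurations. For $x,y\in X$, put
$$B_{xy}=\sum_{\gamma\in\Gamma}\lambda\big([\gamma\tau_{b_x},\gamma\tau_{a_x};\tau_{b'_y},\tau_{a'_y}]\big).$$
By Lemma \ref{lem_cross}, the term indexed by $\gamma$ has valuation $d(\gamma P_x,P'_y)$. The sum converges since $\Gamma$ is discrete. By Proposition \ref{prop_paths} (\ref{P2}), we have $\ord_p(B_{xx})=m$, and $\ord_p(B_{xy})>m$ for $x\neq y$. Therefore \emph{the matrix $B=(B_{xy})$ is invertible}.

Let $W\subset\C_p^X$ be the space of vectors $\alpha$ such that
$$\sum_{x\,:\,a_x\in w}\alpha_x=0\quad\text{and}\quad\sum_{x\,:\,b_x\in w}\alpha_x=0$$
for every orbit of vertices $w$. Define $W'$ in the same way with $a'_x$ and $b'_x$. By Proposition \ref{prop_paths} (\ref{P1}), their codimensions are at most $|S_1|+|S_2|$ and $|S_3|+|S_4|$ respectively. Viewing $B$ as a bilinear form and using Proposition \ref{prop_paths} (\ref{P3}), we get
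\begin{equation}\label{eq_rankB}
\rank(B|_{W\times W'})\geq |X|-\sum_i|S_i|\geq\frac{\delta n}{8}=\frac{n}{400000\,p}.
\end{equation}

It remains to relate $B|_{W\times W'}$ to $\kappa_\lambda$. For an oriented path $P$, let $\mathbf{1}_P$ be the function equal to $1$ on the edges of $P$, to $-1$ on the opposite edges, and to $0$ elsewhere. Orient $P_x$ from $a_x$ to $b_x$. For $\alpha\in W$, put
$$c_\alpha=\sum_{x\in X}\alpha_x\sum_{\gamma\in\Gamma}\mathbf{1}_{\gamma P_x}.$$
The sum is locally finite and $\Gamma$-invariant. The function $\mathbf{1}_P$ is harmonic away from the endpoints of $P$. The contributions of the endpoints cancel by the definition of $W$, since the tips have trivial stabilizers. Hence $c_\alpha\in C(\Gamma)$. For $y\in X$, put
$$f_y(z)=\lambda\Big(\frac{z-\tau_{b'_y}}{z-\tau_{a'_y}}\Big).$$
The next lemma is a form of the Manin--Drinfeld formula for periods.

\begin{lem}\label{lem_integral}
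For $\alpha\in W$ and $y\in X$, we have $\int f_y\,d\mu_{c_\alpha}=\sum_{x\in X}\alpha_xB_{xy}$.
\end{lem}

\begin{proof}
Put $F(v)=f_y(\tau_v)$ for a vertex $v\notin P'_y$, and $F(v)=0$ for $v\in P'_y$. No path $\gamma P_x$ meets $P'_y$. We have
\begin{equation}\label{eq_diff}
f_y(z_1)-f_y(z_2)=\lambda([z_1,z_2;\tau_{b'_y},\tau_{a'_y}]).
\end{equation}
The term of $B_{xy}$ indexed by $\gamma$ is therefore $F(\gamma b_x)-F(\gamma a_x)$, which is the sum of $F(t(e))-F(s(e))$ over the edges $e$ of $\gamma P_x$. By Lemma \ref{lem_cross}, these differences tend to $0$ as $e$ goes to infinity. We may thus rearrange the terms, and we get
$$\sum_x\alpha_xB_{xy}=\sum_e c_\alpha(e)\big(F(t(e))-F(s(e))\big),$$
where $e$ runs through the edges oriented away from $o'_y$.

By harmonicity, the partial sum over the edges within distance $r$ of $o'_y$ equals
$$\sum_{d(o'_y,\,t(e))=r}\mu_{c_\alpha}(U_e)\,F(t(e)).$$
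By (\ref{eq_diff}) and Lemma \ref{lem_cross}, for $r$ large the function $f_y-F(t(e))$ has valuation at least $r-R$ on $U_e$. Since $\mu_{c_\alpha}$ is bounded, these partial sums converge to $\int f_y\,d\mu_{c_\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rank}]
Let $\beta\in W'$. Grouping the tips by orbits, we see that the divisor $\sum_y\beta_y\big((\tau_{b'_y})-(\tau_{a'_y})\big)$ is a linear combination of divisors of the form $(\gamma\tau)-(\tau)$. By (\ref{eq_kappa}), the linear form $c\mapsto\sum_y\beta_y\int f_y\,d\mu_c$ therefore vanishes on $\Ker(\kappa_\lambda)$.

By Lemma \ref{lem_integral}, any $\alpha\in W$ with $\kappa_\lambda(c_\alpha)=0$ is thus orthogonal to $W'$ for $B$. Hence $\rank(\kappa_\lambda)\geq\rank(B|_{W\times W'})$, and we conclude by (\ref{eq_rankB}).
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main_thm} (\ref{main_2})}
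Let $N>1$ and let $q$ be its largest prime factor. Put $D=N$ if $\omega(N)$ is odd, and $D=N/q$ otherwise. Let $\mathcal{O}$ be an Eichler order of level $N/D$ in the definite quaternion algebra over $\Q$ of discriminant $D$. This algebra is split at $p$, and
$$\Gamma=\mathcal{O}[1/p]^\times/\Z[1/p]^\times$$
is a discrete cocompact subgroup of $\PGL_2(\Q_p)$.

We check the hypothesis of Theorem \ref{thm_rank}, using standard facts from \cite[Chapters 25, 28 and 30]{Voi}. By strong approximation, the orbits of vertices correspond bijectively to the right ideal classes of $\mathcal{O}$. The left order of the class attached to $v$ is the order $\mathcal{O}_v$ of elements of $\mathcal{O}[1/p]$ which preserve a lattice representing $v$. Eichler's mass formula gives
$$n\geq\frac{\varphi(D)\psi(N/D)}{12}\geq\frac{\varphi(N)}{12}.$$

If $v$ is not regular, then $\mathcal{O}_v$ contains a non-scalar element of reduced norm $p^j$ with $j\leq 110$. So one of a finite list of imaginary quadratic orders, depending only on $p$, embeds optimally in $\mathcal{O}_v$. By Eichler's formula for optimal embeddings, a quadratic order of class number $h$ embeds optimally in $\mathcal{O}_v$ for at most $2^{\omega(N)}h$ orbits of vertices. Thus only $O_p(2^{\omega(N)})=o(\varphi(N))$ orbits are not regular. For $N$ large, Theorem \ref{thm_rank} gives
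\begin{equation}\label{eq_rankN}
\rank(\Li_\Gamma-\Li_0)\geq\frac{1}{400000\,p}\cdot\frac{\varphi(N)}{12}.
\end{equation}

By the Jacquet--Langlands correspondence, $C(\Gamma)$ is isomorphic, as a module for the Hecke operators prime to $Np$, to the subspace of $S_2(\Gamma_0(Np),\C_p)$ which is new at the primes dividing $Dp$ and on which $U_p=1$. The operator $\Li_\Gamma$ commutes with these Hecke operators. It acts by $\Li(f)$ on the line of a split form $f\in\cF_2(Np)$ \cite{Tei,IoS}.

These lines span $C(\Gamma)$ if $D=N$. Otherwise their sum has codimension at most $2\,|\cF_2(Dp)|=O_p(\varphi(N)/q)$. This is $o(\varphi(N))$, because $q\to\infty$ with $N$. By (\ref{eq_rankN}) and (\ref{eq_dim}), the split forms with $\Li(f)\neq\Li_0$ make up a proportion at least
$$\frac{1}{400000\,p(p-1)}-o(1)$$
of $\cF_2(Np)$, where the error does not depend on $\Li_0$. This exceeds $10^{-6}p^{-2}$ for $N$ large. \qed

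\section{Proof of the main theorem in higher weight}

In this section $k\geq 4$ is even, $G=\GL_2(\Q_p)$, and $\Gamma$ is the group of matrices in $\SL_2(\Z[1/p])$ which are upper triangular modulo $N$. All implied constants are absolute.

\subsection{Results concerning the $p$-adic Langlands correspondence}
Let $E$ be a sufficiently large finite extension of $\Q_p$, with ring of integers $\mathcal{O}_E$, uniformizer $\varpi$ and residue field $\F$. In particular, $E$ contains $\Li_0$ and the coefficients of all forms in $\cF_k(Np)$. Let $\Pi$ be the unitary $E$-Banach representation of $G$ which Breuil attaches to the weight $k$ and the $\Li$-invariant $\Li_0$, and let $\Pi^*$ be its continuous dual. We use the following results.

\begin{thm}\label{thm_Langlands}
\begin{enumerate}
\item\label{L1} \emph{(Breuil \cite[\S 1.1]{Br10})} Let $f\in\cF_k(Np)$ satisfy $\Li(f)=\Li_0$. The $f$-eigenspace of the Hecke operators prime to $Np$ on $\Symb_\Gamma(\Pi^*)$ has dimension at least $2$.
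\item\label{L2} \emph{(Colmez \cite{Col10}, Berger \cite{Ber}; see \cite[\S 1]{CDP} for all $p$)} Let $\Theta\subset\Pi$ be a $G$-stable unit ball. Then $\Theta/\varpi\Theta$ has finite length. Either it is irreducible and supersingular, or its semisimplification is contained in that of a direct sum of two principal series.
\end{enumerate}
\end{thm}

Breuil states (\ref{L1}) for a larger group, and for an unramified twist of $\Pi$ depending on $a_p(f)$. The twist disappears on restriction to $\Gamma$. The two dimensions correspond to the two signs of modular symbols.

We also recall the classification of Barthel--Livné \cite{BL} and Breuil \cite{Br03}. Put $\sigma_r=\Sym^r\F^2$. The compact induction of $\sigma_r$ from $\GL_2(\Z_p)\Q_p^\times$ to $G$ is a direct sum of copies of $\sigma_r$ indexed by the vertices of $\cT$. It has a Hecke operator $T$, which sends the copy at a vertex into the sum of the copies at its neighbours. Let $\pi(r,a)$ be the cokernel of $T-a$. Up to a twist by a character of the determinant, the following hold.
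\begin{itemize}
\item A supersingular representation is $\pi(r,0)$ with $0\leq r\leq(p-1)/2$. In particular $r\leq p-2$.
\item An irreducible principal series is $\pi(r,a)$ with $a\neq 0$ and $0\leq r\leq p-2$.
\item A reducible principal series has two constituents, the trivial representation $\mathbf{1}$ and the Steinberg representation $\St$.
\end{itemize}

\subsection{Modular symbols modulo $p$}
For a smooth $\F$-representation $\pi$ of $G$, with linear dual $\pi^\vee$, put
$$h(\pi)=\dim_\F\Symb_\Gamma(\pi^\vee).$$
This is unchanged by twisting $\pi$. It is subadditive in short exact sequences, because $\Symb_\Gamma$ is left exact.

\begin{lem}\label{lem_weight}
For $0\leq r\leq p-2$, we have $\dim\Symb_{\Gamma_0(N)}(\sigma_r^\vee)\leq(r+1)\psi(N)/6+O(2^{\omega(N)})$.
\end{lem}

\begin{proof}
We may assume that $-1$ acts trivially on $\sigma_r$, since otherwise the space is zero. Let $V$ be the $\PSL_2(\Z)$-module induced from $\sigma_r^\vee$. It has dimension $(r+1)\psi(N)$. Let $s$ and $t$ be the usual generators of $\PSL_2(\Z)$, of orders $2$ and $3$. By Shapiro's lemma and Manin's relations, our space is the intersection of $V_2=\Ker(1+s)$ and $V_3=\Ker(1+t+t^2)$.

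The sum $V_2+V_3$ contains $(1-s)V+(1-t)V$. Its codimension is therefore at most the dimension of the $\Gamma_0(N)$-coinvariants of $\sigma_r^\vee$. This is at most $1$, as $\sigma_r$ is irreducible under $\Gamma_0(N)$.

As a module over $\F[\langle s\rangle]$ or $\F[\langle t\rangle]$, the space $V$ is the direct sum of a free module and of one copy of $\sigma_r^\vee$ for each elliptic point of $X_0(N)$ of the relevant order. There are at most $2^{\omega(N)}$ such points. If $p\geq 5$, the action on each copy is semisimple, and its eigenvalues run cyclically through the square or cube roots of unity. If $p\leq 3$, each copy has dimension at most $2$. In both cases,
$$\dim V_2=\tfrac12\dim V+O(2^{\omega(N)}),\qquad\dim V_3=\tfrac23\dim V+O(2^{\omega(N)}).$$
The lemma follows since $\frac12+\frac23-1=\frac16$.
\end{proof}

\begin{lem}\label{lem_constituents}
Put $A=(p-1)\psi(N)/6$.
\begin{enumerate}
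\item If $\pi$ is supersingular, then $h(\pi)\leq 2A+O(2^{\omega(N)})$.
\item If $\pi$ is an irreducible principal series, then $h(\pi)\leq A+O(2^{\omega(N)})$.
\item We have $h(\mathbf{1})+h(\St)\leq A+O(2^{\omega(N)})$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\Gamma$ acts on $\cT$ with a single edge as fundamental domain. The stabilizer of this edge is $\Gamma_0(Np)$. The stabilizers of its vertices are $\Gamma_0(N)$ and a conjugate of $\Gamma_0(N)$ by a diagonal matrix normalizing $\Gamma$. By Frobenius reciprocity,
$$h(\pi(r,a))\leq 2\dim\Symb_{\Gamma_0(N)}(\sigma_r^\vee).$$
If $a\neq 0$, the relation $T=a$ shows that $\pi(r,a)$ is spanned by the copies of $\sigma_r$ at the vertices of one of the two orbits. The factor $2$ can then be dropped. The first two assertions now follow from Lemma \ref{lem_weight}, since $r+1\leq p-1$.

The dual of $\St$ is the space of $\F$-valued harmonic cocycles on $\cT$, and $\Gamma$ is generated by the two vertex stabilizers. So $h(\St)$ and $h(\mathbf{1})$ are the dimensions of the kernels of the trace and pull-back maps
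\begin{equation}\label{eq_degeneracy}
\Symb_{\Gamma_0(Np)}(\F)\to\Symb_{\Gamma_0(N)}(\F)^2,\qquad\Symb_{\Gamma_0(N)}(\F)^2\to\Symb_{\Gamma_0(Np)}(\F)
\end{equation}
attached to the two degeneracy maps.

For $M$ squarefree, $X_0(M)$ has $O(2^{\omega(M)})$ cusps and elliptic points. Hence the space $\Symb_{\Gamma_0(M)}(\F)$ and its subquotient $H^1(X_0(M),\F)$ both have dimension $\psi(M)/6+O(2^{\omega(M)})$. On these subquotients, the maps (\ref{eq_degeneracy}) induce the usual trace and pull-back. They are adjoint for Poincaré duality, so they have the same rank.

By Ihara's lemma in the form of \cite[Theorem 4.3]{Rib}, the kernel of $J_0(N)^2\to J_0(Np)$ is isomorphic to the Shimura subgroup of $J_0(N)$. This group is dual to a quotient of $(\Z/N\Z)^\times$. So the kernel of the pull-back on $H^1(X_0(N),\F)^2$ has dimension at most $\omega(N)$. Both maps (\ref{eq_degeneracy}) therefore have rank at least $\psi(N)/3-O(2^{\omega(N)})$. We conclude that $h(\mathbf{1})=O(2^{\omega(N)})$ and
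\[
h(\St)\leq\frac{(p+1)\psi(N)}{6}-\frac{\psi(N)}{3}+O(2^{\omega(N)})=A+O(2^{\omega(N)}).\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main_thm} (\ref{main_k})}
Let $Z$ be the number of $f\in\cF_k(Np)$ with $\Li(f)=\Li_0$. Distinct newforms have distinct systems of Hecke eigenvalues. By Theorem \ref{thm_Langlands} (\ref{L1}), there is thus a subspace $V\subset\Symb_\Gamma(\Pi^*)$ of dimension $2Z$.

Put $\Theta^*=\Hom_{\mathcal{O}_E}(\Theta,\mathcal{O}_E)$ and $V^0=V\cap\Symb_\Gamma(\Theta^*)$. Since $\mathscr{D}_0$ is finitely generated over $\Z[\Gamma]$ and $\Pi$ is unitary, every element of $V$ is bounded. So $V^0$ is a lattice in $V$. Reduction modulo $\varpi$ embeds $V^0/\varpi V^0$ in $\Symb_\Gamma((\Theta/\varpi\Theta)^\vee)$. By Theorem \ref{thm_Langlands} (\ref{L2}) and Lemma \ref{lem_constituents}, we get
$$2Z\leq h(\Theta/\varpi\Theta)\leq 2A+O(2^{\omega(N)}),$$
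as required. \qed

\section{Applications}

\subsection{Proportions of newforms}
We prove Corollary \ref{cor_prop}. For $k=2$, it is contained in Theorem \ref{main_thm} (\ref{main_2}). Let $k\geq 4$, and let $N$ be $1$ or a prime. By Theorem \ref{main_thm} (\ref{main_k}) and (\ref{eq_dim}), the proportion of $f\in\cF_k(Np)$ with $\Li(f)=0$ is at most
$$\frac{2}{k-1}\cdot\frac{\psi(N)}{\varphi(N)}+O\Big(\frac{1}{pN}\Big)$$
when $pN$ is large. The ratio $\psi(N)/\varphi(N)$ equals $1$ for $N=1$, and tends to $1$ as $N\to\infty$ through the primes. Since $2/(k-1)\leq 2/3$, both assertions follow. \qed

\subsection{The order of the exceptional zero}
We prove Theorem \ref{thm_simple}. The root number of $f\in\cF_k(p)$ is $-(-1)^{k/2}a_p(f)/p^{k/2-1}$. For $k\equiv 2$ modulo $4$, the split forms are therefore exactly those of root number $+1$. As $p\to\infty$, their number is asymptotic to $(k-1)p/24$ \cite[\S 2]{ILS}. By the theorem of Iwaniec and Sarnak \cite{IS} (see also \cite[\S 1]{ILS}), a proportion at least $1/2-o(1)$ of them have $L(f,k/2)\neq 0$.

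By Theorem \ref{main_thm} (\ref{main_k}) with $N=1$, at most $p/6+O(1)$ forms have $\Li(f)=0$. This is a proportion at most $4/(k-1)+o(1)$ of the split forms. So a proportion at least $\frac12-\frac4{k-1}-o(1)$ of the split forms have both $L(f,k/2)\neq 0$ and $\Li(f)\neq 0$. For these forms, (\ref{eq_MTT}) shows that the zero of $L_p(f,s)$ at $s=k/2$ is simple. \qed

\end{document}
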